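\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The Polynomial Method and the Removal of Four-Term Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the arithmetic removal lemma for four-term progressions in $\F_p^n$, $p\ge5$, with a triple exponential bound. In particular, multi-colored sets with no four-term progression have size at most $p^n/(\log\log n)^c$.
\end{abstract}

The method of Croot, Lev, and Pach \cite{CLP} gave a satisfying quantitative theory of three-term equations in $\F_p^n$. There are power savings for progression-free sets \cite{EG} and for multi-colored sum-free sets \cite{BCC,Kl}, and there is a polynomial triangle removal lemma \cite{FL}. Ellenberg \cite{Ell} showed that the first two results follow from a single covering theorem for sumsets. This theory has not extended to four-term progressions, whose tensor has full slice rank \cite{KL}. (In $(\mathbb Z/4\mathbb Z)^n$, where such progressions degenerate, Karam \cite{Ka} has obtained a power saving.) The removal lemma does hold for four-term progressions, by hypergraph regularity \cite{KSV,Sh} or by higher-order arithmetic regularity \cite{BFHHL}. To our knowledge, however, no proof has given a bound better than a tower of unbounded height. Density increment arguments, including the recent quasipolynomial bounds in Szemer\'edi's theorem \cite{OAI}, concern a single set and do not yield removal lemmas.

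Here we show that the polynomial method does apply to four-term progressions, and that it brings the height of the tower down to three. A typical dense set supports a polynomial of about half the maximal degree, and four such polynomials are exactly on the borderline of the Chevalley--Warning theorem. We get across the borderline by showing that, at a suitable scale, the set of popular completions of a progression is nearly a hypersurface of low degree. The small error in this approximation is absorbed by an inequality of Nie and Wang \cite{NW}.

Fix a prime $p\ge5$ and put $G=\F_p^n$. All constants may depend on $p$, and $C$ denotes a large integer which may change between statements. A \emph{progression} is a quadruple $(x,x+d,x+2d,x+3d)$, where $d=0$ is allowed.

\begin{thm}\label{main}
Let $0<\varepsilon<1/2$ and $1/\delta=\exp\exp\exp(\varepsilon^{-C})$. Suppose that $A_0,\dots,A_3\subset G$ and that $A_0\times\dots\times A_3$ contains at most $\delta|G|^2$ progressions. Then all of these progressions can be destroyed by deleting at most $\varepsilon|G|$ elements from each $A_t$.
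\end{thm}

In the next two statements $n$ is large and $c>0$ is a constant.

\begin{cor}\label{colored}
Let $(a_0^i,\dots,a_3^i)$, $1\le i\le N$, be quadruples in $G$ such that $(a_0^i,a_1^j,a_2^k,a_3^l)$ is a progression exactly when $i=j=k=l$. Then $N\le p^n/(\log\log n)^c$.
\end{cor}

\begin{proof}
The sets $A_t=\{a_t^i\}_i$ have $N$ elements each. They span just $N\le|G|$ progressions, and a deletion destroys only one. Apply Theorem~\ref{main} with $\delta=1/|G|$.
\end{proof}

We also get a four-term form of Ellenberg's theorem. Let $\Pi(S_1,S_2,S_3)$ be the set of $x$ for which there is a $d$ with $x+td\in S_t$ for $t=1,2,3$.

\begin{cor}\label{cover}
Any $S_1,S_2,S_3\subset G$ have subsets $S_t'\subset S_t$, of total size at most $p^n/(\log\log n)^c$, such that
\[
\Pi(S_1,S_2,S_3)=\Pi(S_1',S_2,S_3)\cup\Pi(S_1,S_2',S_3)\cup\Pi(S_1,S_2,S_3').
\]
\end{cor}

\begin{proof}
A random choice of $O(|G|^{1/2}\log|G|)$ elements of $S_1$ accounts for all $x$ admitting at least $|G|^{1/2}$ values of $d$. Let $S_0$ be the rest of $\Pi(S_1,S_2,S_3)$, and apply Theorem~\ref{main} to $S_0,\dots,S_3$ with $\delta=|G|^{-1/2}$. The elements deleted from $S_1,S_2,S_3$ account for every surviving element of $S_0$. Each deleted element of $S_0$ needs one more element of $S_1$.
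\end{proof}

The proof of Theorem~\ref{main} uses two analytic facts, which we state now and prove afterwards. Given $A_1,A_2,A_3$, put
\[
w(x)=\E_{d\in G}\prod_{t=1}^3 1_{A_t}(x+td),\qquad U(\tau)=\{x:w(x)\ge e^{-\tau}\}.
\]
Throughout, $\tau$ is a sufficiently large integer.

\begin{prop}\label{bog}
Suppose $A_0\times\dots\times A_3$ contains at least $e^{-\tau}|G|^2$ progressions. Then there is a nonempty $Z\subset G$, defined by at most $\tau^C$ equations of degree at most two, with
\[
|Z\cap A_0|\ge e^{-2\tau}|Z|\qquad\text{and}\qquad |Z\setminus U(\tau^C)|\le e^{-4\tau}|Z|.
\]
\end{prop}

\begin{prop}\label{single}
Let $\lambda_0,\dots,\lambda_3\in\F_p$ be distinct, and let $S\subset G$ have density at least $e^{-\tau}$. Then at least $\exp(-\tau^C)|G|^2$ pairs $(x,d)$ satisfy $x+\lambda_td\in S$ for all $t$.
\end{prop}

The first proposition supplies the hypersurface.

\begin{lem}\label{sandwich}
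For any $A_1,A_2,A_3$ there is a polynomial $P$ of degree at most $\tau^C$ such that $U(\tau)\setminus\{P=0\}$ and $\{P=0\}\setminus U(\tau^C)$ both have density at most $e^{-\tau}$.
\end{lem}

\begin{proof}
We choose sets $Z_1,Z_2,\dots$ in turn. As long as the part of $U(\tau)$ not yet covered has density at least $e^{-\tau}/2$, we use it as $A_0$ in Proposition~\ref{bog}, with parameter $3\tau$, to get the next $Z_i$. At least $e^{-6\tau}|Z_i|$ points of $Z_i$ are new, so $\sum|Z_i|\le e^{6\tau}|G|$. Hence $\bigcup Z_i\setminus U(\tau^C)$ has density at most $e^{-6\tau}$.

Each $1_{Z_i}$ is a polynomial of degree $\tau^{O(1)}$. Following Razborov and Smolensky \cite{Ra,Sm}, choose $c_{ij}\in\F_p$ at random and put
\[
P=\prod_{j=1}^{2\tau}\Big(1-\Big(\sum_i c_{ij}1_{Z_i}\Big)^{p-1}\Big).
\]
Then $P=1$ off $\bigcup Z_i$, while at each point of $\bigcup Z_i$ it vanishes with probability $1-p^{-2\tau}$. Some choice therefore works.
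\end{proof}

Let $M_d$ be the dimension of the space of polynomial functions of degree at most $d$ on $\F_p^m$. Say that $a\in A\subset\F_p^m$ is \emph{$d$-good for $A$} if some such function vanishes outside $A$ but not at $a$. The functions of degree at most $d$ supported on $A$ form a space of dimension at least $|A|-(p^m-M_d)$, so
\begin{equation}\label{good}
\text{all but at most $p^m-M_d$ points of $A$ are $d$-good for $A$.}
\end{equation}
When $A$ is nearly everything, much smaller degrees suffice.

\begin{thm}[Nie--Wang \cite{NW}]\label{nw}
For $E\subset\F_p^m$, all but at most $p^m|E|/M_d$ points of $\F_p^m$ are $d$-good for the complement of $E$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose the conclusion fails. Take a maximal family $\mathcal M$ of progressions in $A_0\times\dots\times A_3$, no two of which agree in any coordinate. Then $|\mathcal M|>\varepsilon|G|$. Let $a=(a_0,\dots,a_3)$ be a random member of $\mathcal M$. Any event is at most $1/\varepsilon$ times as likely for $a_t$ as for a uniform element of $G$.

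Put $D=(p-1)m$. The ratio $M_d/p^m$ is the probability that a sum of $m$ independent uniform elements of $\{0,\dots,p-1\}$ is at most $d$. By Hoeffding's inequality and the Berry--Esseen theorem, there are $s=O(\sqrt{\log(1/\varepsilon)})$ and a large constant $C_1$ such that
\[
M_{D/2+s\sqrt m}\ge(1-\varepsilon/10)p^m,\qquad M_{D/2-(3s+1)\sqrt m}\ge\varepsilon^{C_1}p^m
\]
whenever $m\ge\varepsilon^{-2C_1}$.

Set $\eta=\varepsilon^{C_1+1}/100$, $\tau_0=\lceil1/\eta\rceil$, and $\tau_{j+1}=\tau_j^{C_2}$, with $C_2$ to be chosen. The sets $U(\tau_j)$ increase, so for some $j\le1/\eta$ the difference $U(\tau_{j+1})\setminus U(\tau_j)$ has density at most $\eta$. Write $U=U(\tau_{j+1})$. The choice of $\delta$ ensures that $\delta\le\eta e^{-\tau_{j+1}}$, so $A_0\cap U$ has density at most $\eta$. Lemma~\ref{sandwich} gives a polynomial $P$ of degree at most $\Delta=\tau_j^C$ such that, provided $C_2\ge C$, the set $\{P=0\}\setminus U$ has density at most $\eta$ and $E=U\cap\{P\ne0\}$ has density at most $2\eta$.

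Take $m=\Delta^2+1$ and a uniformly random linear map $\phi:\F_p^m\to G$, independent of $a$. We claim that with probability at least $1/2$:
\begin{itemize}
\item for $t=1,2,3$, the origin is $(D/2+s\sqrt m)$-good for $\phi^{-1}(A_t-a_t)$;
\item the origin is $(D/2-(3s+1)\sqrt m)$-good for the complement of $\phi^{-1}(E-a_0)$;
\item $P(a_0)\ne0$.
\end{itemize}
Indeed, for uniform $x\in G$, the law of $\phi^{-1}(A_t-x)$ is translation invariant. By \eqref{good}, the probability that the origin lies in this set without being good is at most $\varepsilon/10$. So the first condition fails with probability at most $3/10$. In the same way, Theorem~\ref{nw} shows that the second fails with probability at most $2\eta/\varepsilon^{C_1+1}=1/50$. The third fails with probability at most $2\eta/\varepsilon$.

When all three conditions hold, let $f_1,f_2,f_3$ and $g$ be the polynomials witnessing goodness, and put $f_0(u)=g(u)P(a_0+\phi(u))$. Write $B_0=G\setminus U$ and $B_t=A_t$ for $t\ge1$. Each $f_t$ is supported on $\phi^{-1}(B_t-a_t)$ and is nonzero at the origin. The polynomial $\prod_{t=0}^3 f_t(u+tv)$ has degree at most $2D+\Delta-\sqrt m<2D$, so its sum over $(u,v)\in\F_p^{2m}$ is zero. It is therefore nonzero at some $(u,v)\ne(0,0)$. Consequently there is a fixed $(u,v)\ne(0,0)$ such that
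\begin{equation}\label{move}
\Pr\big[a_t+\phi(u+tv)\in B_t\text{ for all }t\big]\ge\gamma:=p^{-2m}/2 .
\end{equation}

We use \eqref{move} to count progressions in $B_0\times\dots\times B_3$. If $u$ and $v$ are independent, the progression in \eqref{move} is uniformly distributed, so there are at least $\gamma|G|^2$. Otherwise it has the form $(a_t+c_th)_t$, where $h$ is uniform in $G$ and $c_t=\alpha+t\beta$ for some $(\alpha,\beta)\ne(0,0)$. If some $c_t$ is zero, the progression determines $a$ and $h$, so there are at least $\varepsilon\gamma|G|^2$.

If no $c_t$ is zero, fix $a$ so that $S=\{h:a_t+c_th\in B_t\text{ for all }t\}$ has density at least $\gamma$. Choose $(\alpha',\beta')$ independent of $(\alpha,\beta)$. The four numbers $\lambda_t=(\alpha'+t\beta')/c_t$ are distinct, and the quadruples $(a_t+c_t(x+\lambda_td))_t$ are progressions, distinct for distinct $(x,d)$. By Proposition~\ref{single}, at least $\exp(-m^{O(1)})|G|^2$ of them lie in $B_0\times\dots\times B_3$.

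In every case we have found $\exp(-\tau_j^{O(1)})|G|^2$ progressions, with an exponent independent of $C_2$. By the definition of $U$, there are at most $\exp(-\tau_j^{C_2})|G|^2$. For large $C_2$ this is a contradiction.
\end{proof}

It remains to prove Propositions \ref{bog} and \ref{single}. Below, $V$ is a finite vector space over $\F_p$. We write $e(z)=\exp(2\pi iz/p)$ and $\hat f(\xi)=\E_xf(x)e(-\xi(x))$. Norms of functions use averages, and norms of Fourier transforms use sums. We quote two theorems.

\begin{thm}[Croot--Sisask \cite{CS}, Sanders \cite{Sa}; see \cite{SS}]\label{ap}
Let $A,J\subset V$ have density at least $\alpha$, let $\Omega\subset V$, and let $0<\eta<1$. There is a subspace $V'$ of codimension $O(\eta^{-2}\log^4(2/\eta\alpha))$ such that, for all $v\in V'$ and for independent uniform $a\in A$ and $j\in J$,
\[
|\Pr[a-j+v\in\Omega]-\Pr[a-j\in\Omega]|\le\eta.
\]
\end{thm}

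\begin{thm}[Green--Tao \cite{GT}, Gowers--Green--Manners--Tao \cite{GGMT}]\label{inv}
If $|f|\le1$ on $V$ and $\|f\|_{U^3}\ge\zeta$, where $0<\zeta\le1/2$, then $|\E_xf(x)e(-P(x))|\ge\zeta^C$ for some polynomial $P$ of degree at most two.
\end{thm}

Fix $\kappa=10^{-9}$. The first lemma is a form of the sifting argument of Kelley and Meka \cite{KM}.

\begin{lem}\label{sift}
Let $\sigma\ge2$ and $A,J\subset V$. Suppose $A$ has density at most $\theta$ in every affine subspace of codimension at most $\sigma^C$. Then, for all but a proportion $e^{-\sigma}$ of $y\in V$,
\[
|(A-y)\cap J|\le(1+\kappa)\theta|J|+e^{-\sigma}|V|.
\]
\end{lem}

\begin{proof}
Put $F(y)=|(A-y)\cap J|/|V|$, $\beta=|J|/|V|$, and $\eta=\kappa/10$. Choose an integer $k=O(\sigma)$ with $e^{-\sigma/k}\ge1-\eta$ and $(1-\eta)^k\le\eta/2$. If the lemma fails, then $L=\|F\|_k\ge(1-\eta)((1+\kappa)\theta\beta+e^{-\sigma})$.

Let $\Omega=\{F\le(1-\eta)L\}$. For $s\in V^k$ put $A_s=\bigcap(A-s_i)$ and $J_s=\bigcap(J-s_i)$. Expanding $F^k$ gives
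\[
\E_s\E_{a,j\in V}1_{A_s}(a)1_{J_s}(j)\big(1-\eta^{-1}1_\Omega(a-j)\big)=\E\, F^k(1-\eta^{-1}1_\Omega)\ge L^k/2 .
\]
So for some $s$, both $A_s$ and $J_s$ have density at least $L^k/2$, and at most a proportion $\eta$ of their differences lie in $\Omega$. By Theorem~\ref{ap}, $\Omega$ has density at most $2\eta$ in some affine subspace of codimension $\sigma^{O(1)}$. The mean of $F$ there is at least $(1-3\eta)L>\theta\beta$. But the hypothesis on $A$ bounds this mean by $\theta\beta$.
\end{proof}

From now on $\lambda_0=0,\lambda_1,\lambda_2,\lambda_3$ are distinct, and $x_t$ means $x+\lambda_td$. Call a set $B\subset V$ of density $\alpha$ \emph{$r$-spread} if, for all but a proportion $e^{-r}$ of $h\in V$, the set $B\cap(B-h)$ has density at most $(1+20\kappa)\alpha^2$ in every affine subspace of codimension at most $r$. The next lemma is the main analytic step: it turns these upper bounds into a lower bound.

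\begin{lem}\label{spread}
Let $B_1,B_2,B_3\subset V$ be $\tau^C$-spread, with densities $\alpha_t\ge e^{-\tau}$. Then, for all but a proportion $e^{-\tau}$ of $x\in V$,
\[
\Pr_d[x_t\in B_t\text{ for }t=1,2,3]\ge\alpha_1\alpha_2\alpha_3/2.
\]
\end{lem}

\begin{proof}
For $g:V\to\mathbb R$ and $y\in V^k$, put $g_y(x)=\prod_ig(x+y_i)$ and $N_k(g)^3=\E_y\sum_\xi|\widehat{g_y}(\xi)|^3$. For even $k$ we have
\begin{equation}\label{holder}
\E_x\Big(\E_d\prod_{t=1}^3g_t(x_t)\Big)^k=\E_y\E_{x,d}\prod_{t=1}^3(g_t)_{\lambda_ty}(x_t)\le\prod_{t=1}^3N_k(g_t).
\end{equation}
The inequality is H\"older's, applied to the Fourier expansion of the average over $(x_1,x_2,x_3)$. These triples are the solutions of one linear equation with nonzero coefficients.

Take $k=2\tau$ and $\ell=10^6$. Let $B$ be one of our sets, $\alpha$ its density, and $f=1_B/\alpha$. We claim that
\begin{equation}\label{restrict}
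N_K(f)^3\le6e^{33\kappa K}\qquad(1\le K\le k\ell).
\end{equation}
Write $H=f_y$ and $H^*(h)=\E_xH(x)H(x+h)$, and let $q=\tau/\kappa$, an even integer. Define $F$ by $\hat F=|\hat H|\hat H$. Since $|\hat F|=\widehat{H^*}$, expanding the $q$th power shows that $\|F\|_q\le\|H^*\|_q$. Also $\|H\|_1^2=\E H^*\le\|H^*\|_q$. Hence
\begin{equation}\label{cube}
\sum_\xi|\hat H(\xi)|^3=\E H\bar F\le\|H\|_\infty^{1/q}\|H\|_1^{1-1/q}\|H^*\|_q\le e^{\kappa K}\|H^*\|_q^{3/2-1/(2q)}.
\end{equation}
Now $\alpha^{2K}H^*(h)$ is the density of an intersection of $K$ independent random translates of $B\cap(B-h)$. Apply Lemma~\ref{sift} $K$ times, with $\sigma=10\tau Kq$. It gives $H^*(h)\le e^{21\kappa K}+1$ outside a set of $(h,y)$ of density $(K+1)e^{-\sigma}$. Since always $H^*\le e^{2\tau K}$, we get $\E_y\|H^*\|_q^q\le(3e^{21\kappa K})^q$. With \eqref{cube}, this proves \eqref{restrict}.

Next we claim that
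\begin{equation}\label{center}
\ell^kN_k(f-1)^3\le2^kN_{k\ell}(f)^3 .
\end{equation}
Give $V$ the uniform measure and $\{1,\dots,\ell\}$ the counting measure. For a function $\Phi$ on $V^\ell$, put $T\Phi(j,z)=\E[\Phi\mid y_j=z]-\E\Phi$. The operator $T$ has norm at most $1$ on $L^2$, by orthogonality, and at most $2$ on $L^\infty$. By Riesz--Thorin its norm on $L^3$ is at most $2^{1/3}$, so by Fubini that of $T^{\otimes k}$ is at most $2^{k/3}$. Since $\E f=1$, the image under $T^{\otimes k}$ of $y\mapsto\widehat{f_y}(\xi)$ is $(j,z)\mapsto\widehat{(f-1)_z}(\xi)$. Summing over $\xi$ gives \eqref{center}.

Finally, put $f_t=1_{B_t}/\alpha_t$ and write $f_1f_2f_3-1=(f_1-1)f_2f_3+(f_2-1)f_3+(f_3-1)$. By \eqref{holder}, \eqref{restrict} and \eqref{center},
\[
\Big\|\E_d\prod_{t=1}^3f_t(x_t)-1\Big\|_k\le3\cdot6^{1/k}(3/\ell)^{1/3}\le1/6 .
\]
So the average is below $1/2$ for at most a proportion $3^{-k}$ of $x$.
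\end{proof}

To apply this we must work inside quadratic varieties. A \emph{factor} is a subspace $V\le G$ together with a tuple $Q$ of quadratic forms on $G$. Let $\ip xy$ be the symmetric vector-valued bilinear form with $\ip xx=Q(x)$. We use the following terms.
\begin{itemize}
\item The \emph{rank} is the least rank on $V$ of a nontrivial linear combination of the forms. It is infinite if there are no forms.
\item An \emph{atom} is a nonempty intersection of a coset of $V$ with a level set of $Q$.
\item A \emph{cell} is a nonempty set of pairs $(x,d)$ obtained by prescribing the cosets of $x$ and $d$ and the values $\ip xx,\ip xd,\ip dd$. On a cell, $x_t$ lies in a fixed atom $Z_t$.
\item A \emph{$(q,l)$-subatom} of an atom is an atom contained in it, for a factor obtained by adjoining at most $q$ forms and lowering $\dim V$ by at most $l$. Subcells are defined likewise.
\item A subset of density $\alpha$ in an atom is \emph{$(\eta,q,l)$-flat} if its density in every $(q,l)$-subatom is at most $(1+\eta)\alpha$.
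\end{itemize}
We recall Warning's theorem: a nonempty subset of an affine space, defined by equations whose degrees sum to $D$, has density at least $p^{-D}$.

We can \emph{regularize} a factor with at most $b$ forms on a product of two cosets of $V$, as follows. If some combination of the forms has rank less than $\rho$, pass to the subspace of $V$ orthogonal, for that combination, to the span of the two cosets. This costs at most $\rho+2$ dimensions. On each product of the smaller cosets, the combination takes constant values at $(x,x)$, $(x,y)$ and $(y,y)$, so one form can be discarded. Repeat separately on each such product. In the end, a cell, an atom, or a product of two atoms is partitioned into objects of the same kind for factors of rank at least $\rho$. The total loss of dimension is at most $b(\rho+2)$.

\begin{lem}\label{equi}
Let a factor have at most $b$ forms and rank at least $\rho$. Choose $z_1,\dots,z_s$ uniformly from given cosets of $V$, subject to prescribed values of all $\ip{z_i}{z_j}$. The following hold up to errors $O(p^{bs^2-\rho/2})$.
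\begin{itemize}
\item[(a)] Each subtuple has the law obtained by imposing only its own conditions (in total variation).
\item[(b)] Each linear character, and hence the indicator of each affine subspace, has the same mean as without the conditions.
\item[(c)] If $s=2$, events depending on $z_1$ are independent of events depending on $z_2$.
\end{itemize}
\end{lem}

\begin{proof}
The density of the tuple is proportional to the sum of the at most $p^{bs^2}$ phases $e(\sum_{i\le j}\mu_{ij}\cdot\ip{z_i}{z_j})$. If $\mu_{jj}\ne0$, the average of such a phase over $z_j$, against any linear character, has modulus at most $p^{-\rho/2}$. If $\mu_{ij}\ne0$ with $i\ne j$, Cauchy--Schwarz gives the same bound for the average over $z_i,z_j$ against any $f(z_i)g(z_j)$ with $|f|,|g|\le1$. In each of (a), (b), (c), these bounds dispose of every term other than those giving the asserted value.
\end{proof}

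An \emph{$m$-frame} in an atom $Z$ is the affine map $\omega(u)=x+\sum u_iv_i$ from $\F_p^m$ to $Z$, where $x\in Z$ and $v_1,\dots,v_m\in V$ are chosen uniformly subject to $\ip x{v_i}=\ip{v_i}{v_j}=0$. Its law is invariant under invertible affine changes of $u$.

\begin{lem}\label{frame}
Let $b$ be large, $0\le r\le b$, and $m\in\{b^3,b^3+1\}$. Let $Z$ be an atom of a factor with at most $b$ forms and rank at least $b^8/2$. Suppose $S\subset Z$ has density at most $\theta$ in every $(0,r)$-subatom. Then, with probability at least $1-e^{-b}$, an $m$-frame $\omega$ is such that $\omega^{-1}(S)$ has density at most $\theta+e^{-b}$ in every affine subspace of codimension at most $r$.
\end{lem}

\begin{proof}
All errors from Lemma~\ref{equi} will be negligible. We do Fourier analysis on the coset containing $Z$. Let $\mu\ge p^{-2b}$ be the density of $Z$ there, and put $f=1_S/\mu$ and $\zeta=p^{-Cb}$. The set $\Gamma=\{\xi:|\hat f(\xi)|\ge\zeta\}$ has size $p^{O(b)}\zeta^{-2}$. Let $f_0$ be the part of the Fourier expansion of $f$ supported on $\Gamma$, and put $\psi=1_S-f_01_Z$. Then $\psi$ is real and supported on $Z$, with $\|\psi\|_2\le p^{O(b)}$ and $\|\psi\|_\infty\le p^{O(b)}/\zeta$. By Lemma~\ref{equi}(b), $|\hat\psi|\le2\zeta$.

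We first estimate $\E\|\psi\circ\omega\|_{U^2}^4$. Degenerate parallelograms contribute $O(p^{-m}\|\psi\|_\infty^4)$. By affine invariance and Lemma~\ref{equi}(a), the others contribute, up to a negligible error, $p^{O(b)}$ times
\[
\E_{x,v,v'}\,1_{Q(v)=0}\,1_{Q(v')=0}\,\psi(x)\psi(x+v)\psi(x+v')\psi(x+v+v').
\]
The remaining orthogonality conditions are automatic here, since $\psi$ is supported on $Z$. The nontrivial Fourier coefficients of $1_{Q(v')=0}$ are negligible, so we may replace this factor by its mean. The display is then at most $\E_v(\E_x\psi(x)\psi(x+v))^2=\sum|\hat\psi|^4\le p^{O(b)}\zeta^2$. Thus, if $C$ is large, with probability at least $1-e^{-b}/2$ every Fourier coefficient of $\psi\circ\omega$ has modulus at most $p^{-r}e^{-b}/2$.

By Lemma~\ref{equi}(b), a fixed nonzero linear form on $V$ kills all the $v_i$ with probability at most $2p^{-m}$. We have $(p|\Gamma|)^{r+1}\le p^{O(b^2)}$. So with probability at least $1-e^{-b}/2$, any $r+1$ or fewer independent elements of $\Gamma$ remain independent when pulled back to $\F_p^m$.

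Suppose both events occur, and let $Y\subset\F_p^m$ be an affine subspace of codimension at most $r$. The elements of $\Gamma$ that are constant on $\omega(Y)$ span a space $\Lambda$ of dimension at most $r$. The mean of $f_0\circ\omega$ on $Y$ equals the mean of $f_0$ on the coset of $\Lambda^\perp$ containing $\omega(Y)$. That is within $p^r\zeta$ of the mean of $f$ on this coset, which is at most $\theta$ plus a negligible error. The mean of $\psi\circ\omega$ on $Y$ is at most $e^{-b}/2$, and the lemma follows.
\end{proof}

The next lemma is a variant of Gowers's linearization argument \cite{Go}.

\begin{lem}\label{linear}
Let $f:V\to[0,1]$ and $0<\zeta<1/2$. There is a list of at most $\zeta^{-C}$ pairs $(\beta,c)$, each a symmetric bilinear form and a linear form, with the following property. For all but a proportion $\zeta$ of $h\in V$, every $\xi$ with $|\E_xf(x)f(x+h)e(-\xi(x))|\ge\zeta$ equals $\beta(h,\cdot)+c$ for some pair in the list.
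\end{lem}

\begin{proof}
By Parseval there are at most $\zeta^{-2}|V|$ such pairs $(h,\xi)$. Suppose that for each $h$ in a set $H$ of density at least $\zeta$, some $(h,\xi_h)$ is not yet accounted for. For suitable unimodular $a_h$, the function
\[
F(x)=\E_h1_H(h)a_hf(x+h)e(-\xi_h(x))
\]
satisfies $\E fF\ge\zeta^2$. Hence $\zeta^4\le\|F\|_2^2\le\E_h\|\bar Ff(\cdot+h)\|_{U^2}\le\|F\|_{U^3}$, the last step by Cauchy--Schwarz.

By Theorem~\ref{inv}, $F$ has correlation $\zeta^{O(1)}$ with some quadratic phase $e(P)$. Write the quadratic part of $P$ as $\beta(x,x)/2$. For at least $\zeta^{O(1)}|V|$ elements $h\in H$, the function $fe(-P)$ then has a Fourier coefficient of size $\zeta^{O(1)}$ at $\xi_h-\beta(h,\cdot)$. It has only $\zeta^{-O(1)}$ such coefficients. So one pair $(\beta,c)$ accounts for $\zeta^{O(1)}|V|$ new pairs $(h,\xi)$. Add it to the list and repeat.
\end{proof}

In the following lemma it is essential that the number of new quadratic forms is $r$, however large $b$ may be.

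\begin{lem}\label{deriv}
Let $\tau\le r\le b$, and let $Z$ be an atom of a factor with at most $b$ forms. Suppose $B\subset Z$ has density $\alpha\ge e^{-\tau}$ and is $(\kappa,r,b^C)$-flat. Then, for all but a proportion $p^{-3b}$ of $h\in V$, the set $B\cap(B-h)$ has density at most $(1+8\kappa)\alpha^2$ in every nonempty intersection of $Z\cap(Z-h)$ with at most $r$ affine hyperplanes.
\end{lem}

\begin{proof}
Identify the coset containing $Z$ with $V$ through a linear projection $G\to V$. Put $\theta=(1+7\kappa)\alpha^2$ and
\[
\psi_h(x)=1_B(x)1_B(x+h)-\theta1_Z(x)1_Z(x+h).
\]
Suppose the lemma fails. For each offending $h$, Warning's theorem shows that $\psi_h$ has mean at least $\zeta_0=\kappa\alpha^2p^{-3b-r}$ on an affine subspace of codimension at most $r$. Expand this mean in Fourier coefficients. Keep only the linear conditions spanned by those frequencies in the expansion at which $|\hat\psi_h|\ge\zeta_0p^{-r}/2$. We obtain an affine subspace $Y_h$, of codimension at most $r$, on which the mean is at least $\zeta_0/2$.

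Apply Lemma~\ref{linear} to $1_B$ and $1_Z$ with $\zeta=\zeta_0p^{-r}/10$, and then the pigeonhole principle. There are a set $H$ of density $\exp(-b^{O(1)})$, at most $r$ pairs $(\beta_i,c_i)$, and constants $k_i$ such that for $h\in H$
\[
Y_h=\{x:\beta_i(h,x)+c_i(x)=k_i\text{ for all }i\},
\]
and such that each $\beta_i(h,h)$ is constant on $H$. Adjoin the forms $\beta_i(x,x)$ to the factor, and intersect $V$ with the kernels of the $c_i$. By polarization, for $h\in H$, whether $x\in Y_h$ depends only on the new atoms containing $x$ and $x+h$. So there are $(r,r)$-subatoms $X,X'$ of $Z$ with
\begin{equation}\label{excess}
\E_{x,y}1_H(y-x)1_X(x)1_{X'}(y)\big(1_B(x)1_B(y)-\theta\big)\ge\zeta_1=\exp(-b^{O(1)}).
\end{equation}

Regularize to a rank $\rho=b^{O(1)}$ which is a sufficiently large power of $b+\log(1/\zeta_1)$. By averaging, we may assume that $X$ and $X'$ are atoms of one factor of rank at least $\rho$, and that \eqref{excess} holds with $x,y$ ranging over their cosets. Both are $(r,b^{O(1)})$-subatoms of $Z$. Up to negligible errors, they have the same density $\mu$ in their cosets, and their nontrivial Fourier coefficients vanish.

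Flatness now shows that $B\cap X$ and $B\cap X'$ have density at most $(1+2\kappa)\alpha\mu$ in every affine subspace of their cosets whose codimension is in the range required by Lemma~\ref{sift}, with $\sigma=\log(4/\zeta_1)$. Thus, for all but a proportion $\zeta_1/4$ of $h$ in the difference of the two cosets,
\[
\E_x1_{B\cap X}(x)1_{B\cap X'}(x+h)\le(1+\kappa)(1+2\kappa)^2\alpha^2\mu^2+\zeta_1/4\le\theta\mu^2+\zeta_1/4 .
\]
On the other hand, $\E_x1_X(x)1_{X'}(x+h)$ differs from $\mu^2$ by a negligible amount in mean square. This contradicts \eqref{excess}.
\end{proof}

\begin{lem}\label{count}
Let $b\ge2\tau^C$, and consider a cell of a factor with at most $b$ forms and rank at least $b^8$. Let $B_t\subset Z_t$ have density at least $e^{-\tau}$ for $0\le t\le3$, and suppose that $B_1,B_2,B_3$ are $(\kappa,\tau^C,b^C)$-flat. Then at least a proportion $e^{-5\tau}$ of the cell satisfies $x_t\in B_t$ for all $t$.
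\end{lem}

\begin{proof}
Let $m=b^3+1$. Choose $(x,d)$ in the cell and $v_1,\dots,v_m\in V$ uniformly, subject to each $v_i$ being orthogonal to $x$, $d$ and every $v_j$. Put $\phi(u)=\sum u_iv_i$ and $B_t'=\phi^{-1}(B_t-x_t)$. By Lemma~\ref{equi}(a), the map $x_t+\phi$ is an $m$-frame in $Z_t$, up to a negligible error. Apply Lemma~\ref{frame} with $r=0$ to $B_t$ and to its complement. With probability $1-O(e^{-b})$, the density of each $B_t'$ is within $e^{-b}$ of the density $\alpha_t$ of $B_t$ in $Z_t$.

Let $r\le\tau^C$ be the spreadness required by Lemma~\ref{spread} with parameter $2\tau$, and fix $t\ge1$. The vector $v_m$ is nearly uniform on $V\cap\{Q=0\}$, so it is exceptional in Lemma~\ref{deriv} with probability $O(p^{-b})$. Condition a frame in $Z_t$ on a nonexceptional value $v_m=h$. Its restriction to each hyperplane $u_m=\text{const}$ is an $(m-1)$-frame in $Z_t\cap(Z_t-h)$. This set is an atom of $(V\cap h^\perp,Q)$, a factor of rank at least $b^8-2b$. By Lemma~\ref{frame}, outside an event of probability $O(e^{-b})$, the intersection of $B_t'$ with its translate by the last basis vector has density at most $(1+9\kappa)\alpha_t^2$ in every affine subspace of codimension at most $r$.

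By affine invariance, the same holds for each nonzero vector of $\F_p^m$. Since $b\ge2r$, Markov's inequality shows that $B_t'$ is $r$-spread with probability $1-O(e^{-r})$.

Lemma~\ref{spread} now shows that, with probability at least $1/2$, at least a proportion $e^{-4\tau}/100$ of pairs $(u,v)$ have $u+\lambda_tv\in B_t'$ for all $t$. For fixed $(u,v)$, the pair $(x+\phi(u),d+\phi(v))$ has the same law as $(x,d)$, which is nearly uniform on the cell. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{single}]
We may assume $\lambda_0=0$. Take $C$ from Lemma~\ref{count} and put $b=\tau^{C+2}$. Start with the atom $Z=G$. If $S\cap Z$ is not $(\kappa,\tau^C,b^C)$-flat, pass to a subatom on which the density of $S$ increases by a factor $1+\kappa$, regularize to rank $b^8$, and keep the densest piece. This stops after $O(\tau)$ steps, with at most $b$ forms and with $V$ of codimension $\tau^{O(1)}$. The cell given by $x\in Z$, $d\in V$ and $\ip xd=\ip dd=0$ has every $Z_t$ equal to $Z$, and has density at least $\exp(-\tau^{O(1)})$ in $G^2$. Apply Lemma~\ref{count} to it.
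\end{proof}

\begin{proof}[Proof of Proposition~\ref{bog}]
Take $\lambda_t=t$, and let $C$ be as in Lemma~\ref{count}. Define parameters for $0\le t\le3$ by
\begin{gather*}
q_3=(4\tau)^C,\quad q_{t-1}=\tau^{16}q_t,\quad b=\tau^2q_0,\quad \eta_t=\tau^{4t-13},\\
\rho_3=b^{C+8},\quad l_t=b^2\rho_t,\quad \rho_{t-1}=b^2l_t .
\end{gather*}
Call $(x,d)$ a \emph{solution} if $x_t\in A_t$ for all $t$. Start with the cell $G^2$. While some $(q_0,l_0)$-subcell has more than twice the current density of solutions, pass to it, regularize to rank $\rho_0$, and keep the densest piece. After at most $2\tau$ steps we reach a cell $\mathcal C_0$ in which the solutions have density $\sigma\ge e^{-\tau}$, and in whose $(q_0,l_0)$-subcells they have density at most $2\sigma$.

Put $\sigma_t=\sigma/(16\tau)^t$. For $t=1,2,3$ in turn, we will replace $A_t$ by a subset $B_t$ which is $(\eta_0,q_t,l_t)$-flat, of some density $\alpha_t$, in a subatom of the current $Z_t$. We will also pass to a subcell $\mathcal C_t$, of rank at least $\rho_t$, such that
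\begin{itemize}
\item[(i)] the remaining solutions have density at least $\sigma_t$ in $\mathcal C_t$;
\item[(ii)] for $1\le s\le t$, the set $B_s$ has density at least $(1-\eta_t)\alpha_s$ in the atom $Z_s$ of $\mathcal C_t$.
\end{itemize}
Step $t$ adjoins at most $\tau^{15}q_t$ forms and costs at most $\tau^{15}l_t$ dimensions in choosing $B_t$, and then costs at most $b(\rho_t+2)$ dimensions more. So there are never more than $b$ forms, and every cell we consider is a $(q_0,l_0)$-subcell of $\mathcal C_0$. Moreover, every later atom $Z_s$, and each of its $(q_3,b^C)$-subatoms, is covered by the flatness of $B_s$.

Here is step $t$. Start with $R=A_t\cap Z_t$. If $R$ has density at least $\sigma_{t-1}/4$ in $Z_t$, then at most $\tau^{15}$ density increments lead to a subatom $Z^j$ in which $B^j=R\cap Z^j$ is $(\eta_0,q_t,l_t)$-flat and at least as dense as $R$ is in $Z_t$. Remove $B^j$ from $R$, and repeat until the density of $R$ falls below $\sigma_{t-1}/4$. At each stage $|Z^j|/|Z_t|\le|B^j|/|R|$, so
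\[
\sum_j|Z^j|/|Z_t|\le1+\log(4/\sigma_{t-1})\le2\tau .
\]

Let $\mathcal C^j$ be the part of $\mathcal C_{t-1}$ on which $x_t\in Z^j$. By Warning's theorem, $Z^j$ has density at least $p^{-2b-\tau^{15}l_t}$ in $Z_t$. This is far larger than the errors in Lemma~\ref{equi} at rank $\rho_{t-1}$. Applying that lemma to the pairs $(x_s,x_t)$, we find that $\sum_j|\mathcal C^j|\le4\tau|\mathcal C_{t-1}|$. We also find that on $\mathcal C^j$, the point $x_t$ is nearly uniform in $Z^j$ and each other $x_s$ is nearly uniform in $Z_s$.

Partition each $\mathcal C^j$ into cells of the factor defining $Z^j$, and regularize these to rank $\rho_t$. Choose a pair consisting of an index $j$ and one of the resulting cells of $\mathcal C^j$, with probability proportional to the size of the cell. Put $B_t=B^j$. At least $\sigma_{t-1}|\mathcal C_{t-1}|/2$ solutions in $\mathcal C_{t-1}$ have $x_t\in\bigcup B^j$, so the expected density of remaining solutions in the chosen cell is at least $2\sigma_t$. This density never exceeds $2\sigma$. Hence (i) holds with probability at least $\sigma_t/(2\sigma)\ge(16\tau)^{-3}/2$.

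For $1\le s\le t$, let $r_s\alpha_s$ be the density of $B_s$ in the new atom $Z_s$. By flatness, $1+\eta_0-r_s\ge0$. By near-uniformity and the previous step, its mean is at most $3\eta_{t-1}$. So (ii) fails with probability at most $9\eta_{t-1}/\eta_t=9\tau^{-4}$. For large $\tau$, some choice therefore satisfies both (i) and (ii).

Now consider the atoms of $\mathcal C_3$. By (i) and Lemma~\ref{equi}(a), the sets $A_0,B_1,B_2,B_3$ have density at least $e^{-2\tau}$ in them. By (ii), the last three are $(\kappa,q_3,b^C)$-flat there. Let $T\subset Z_0$ have density at least $e^{-4\tau}$. Lemma~\ref{count}, with parameter $4\tau$, gives
\[
|G|\sum_{x\in T}w(x)\ge e^{-20\tau}|\mathcal C_3|\ge\exp(-\tau^{O(1)})|G|^2 .
\]
So every such $T$ meets $U(\tau^{C'})$, for a suitable constant $C'$. We take $Z=Z_0$.
\end{proof}

\begin{rem}
Several ingredients of the analytic argument have precedents. Proposition~\ref{single} is a finite field counterpart of the four-term case of \cite{OAI}. Lemma~\ref{deriv} is modeled on the shift comparison theorem of that paper, which also stresses that the number of new equations must not depend on the number of old ones. Passing to subspaces inside quadratic varieties is an idea of Green and Tao \cite{GT2}, and greedy decompositions into flat pieces appear in \cite{AFKLM}. In the proof of Theorem~\ref{main}, the use of a random subspace to bring in the polynomial method follows Fox and Lov\'asz \cite{FL}.
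\end{rem}

\begin{question}
Is there a power saving in Corollary~\ref{colored}? Our argument falls well short of one. Each change of scale raises $\tau$ to a fixed power, and we need $\varepsilon^{-O(1)}$ scales to be sure that $U(\tau)$ is stable at one of them.
\end{question}

\begin{question}
Can the triangle removal lemma in cyclic groups be proved with a tower of bounded height? This would give an elementary bound for the function $g(N)$ that Ellenberg asks about in \cite{Ell}. We have not been able to do so. The natural analogue of Proposition~\ref{bog} would produce Bohr sets, and we know no substitute for the fact that a union of many varieties of small codimension is nearly a hypersurface of low degree.
\end{question}

\end{document}
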